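\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\z}{\mathfrak z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\pf}[1]{\medskip\noindent{\it #1}\ }
\newcommand{\qed}{\hfill q.e.d.\medskip}
\begin{document}

\centerline{\Large\bf A Cartan type identity along flats and}
\centerline{\Large\bf isoparametric hypersurfaces in real Grassmannians}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a Cartan type identity in several variables for isoparametric
hypersurfaces in simply connected symmetric spaces of compact type, without
assuming curvature-adaptedness. With it we classify the isoparametric
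hypersurfaces in all real Grassmannians of rank at least two and in all
irreducible spaces of maximal rank. They are homogeneous, apart from the level
sets of the sectional curvature functions of Osserman tensors with two
eigenvalues, which lie in the Grassmannians of $2$-planes.
\end{abstract}

\section{Introduction}
A hypersurface is {\it isoparametric} if it and its nearby parallel
hypersurfaces have constant mean curvature. Throughout, $N=G/K$ is a simply
connected symmetric space of compact type, and isoparametric hypersurfaces are
compact and connected. They are then the equifocal hypersurfaces of Terng and
Thorbergsson ([TT], [HLO]). We call one {\it homogeneous} if it is an orbit of
a group of isometries of $N$. In irreducible spaces the homogeneous ones were
classified by Kollross [Kol].

Christ [Chr] proved that irreducible equifocal submanifolds of codimension at
least two are homogeneous. This left open the classification in codimension
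one. It has been carried out in spheres (see [M\"u], [FKM], [Chi]), and there
is extensive work in the other spaces of rank one ([D], [DG], [DMR]) and in
products of spheres ([U], [W]). To our knowledge, no classification was known
in any irreducible compact space of rank greater than one. We give it for all
real Grassmannians and for all irreducible spaces of maximal rank.

Theorem A below extends an identity of Koike [Koi]. For curvature-adapted hypersurfaces he
proved a Cartan type identity at each complex focal radius. In the non-compact
case he evaluated it at an extremal complex focal radius, where the terms
cannot cancel, and obtained homogeneity. We replace the complexified normal
geodesic by a complexified flat. Our use of an extreme ray of a
cone of exponents resembles his use of the extremal radius.

An isoparametric hypersurface $M$ has two focal submanifolds $F_\pm$, of
codimensions $m_\pm+1\ge2$. Let $s:N\to[0,\pi]$ be the distance from $F_+$,
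rescaled so that $F_-=s^{-1}(\pi)$. Put $v={\rm grad}\,s$ and $A=-\nabla v$,
and let $s_0$ be the value of $s$ on $M$. At a point of $M$, let $\z$ be the
kernel of the Jacobi operator $R(\cdot,v)v$ and put $\p_+=\z^\perp$. For
$H\in\z$, choose a maximal flat tangent to $v$ and $H$. Let $\Lambda_H$ be the
operator on $\p_+$ which equals $\alpha(H)$ on the root space of each root
$\alpha$ with $\alpha(v)>0$. Put $\Lambda=\Lambda_v$. We shall see that
$A\z=0$, so we can define on $\p_+^{\C}$
$$B=\Lambda^{-1/2}A\Lambda^{-1/2},\qquad S=-(I+iB)(I-iB)^{-1}.$$
The operator $S$ is symmetric and unitary.

\hd{Theorem A.}{\sl At every point of $M$ and for every $H\in\z$ we have
$$\det\big(I-e^{2i\Lambda_H}S\big)=(1-\chi)^{m_+}(1+\chi)^{m_-},\qquad
\chi=e^{i(s_0+\la v,H\ra)},\leqno(1.1)$$
$$2\tr\Lambda_H=(m_++m_-)\la v,H\ra.\leqno(1.2)$$}

\hd{Remark 1.1.} For $H\in\R v$, (1.1) says that the volume density of the
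parallel hypersurfaces is a multiple of $\sin^{m_+}(s/2)\cos^{m_-}(s/2)$. So
the Laurent series of its logarithmic derivative at a focal radius has no
constant term. For curvature-adapted $M$ this is Theorem A of [Koi]. Our
applications use the remaining directions of $\z$.

\medskip
We say that $N$ has {\it maximal rank} if its rank equals that of $G$. The
irreducible spaces of this kind are $SU(n)/SO(n)$, $Sp(n)/U(n)$, the
Grassmannians $\widetilde G_k(\R^n)$ of oriented $k$-planes with $n=2k$ or
$2k+1$ ($n\ne2,4$), and the exceptional spaces EI, EV, EVIII, FI and G.

\hd{Theorem B.}{\sl Every isoparametric hypersurface in an irreducible space
$N$ of maximal rank is homogeneous.}

\medskip
By the list in [Kol], it follows that EI, EV and EVIII contain no isoparametric
hypersurface at all.

Call an algebraic curvature tensor $\mathcal R$ on $\R^n$ {\it admissible} if,
for every unit vector $x$, the Jacobi operator $\mathcal R(\cdot,x)x$ on
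$x^\perp$ has exactly the eigenvalues $1$ and $-1$, each of multiplicity at
least two. Such a tensor is an Osserman tensor. Its sectional curvature is a
function $K_{\mathcal R}$ on $\widetilde G_2(\R^n)$. Our main result is the
following.

\hd{Theorem C.}{\sl Let $M$ be an isoparametric hypersurface in
$\widetilde G_k(\R^n)$, where $2\le k\le n/2$ and $n\ge5$. Then $M$ is
homogeneous, or $k=2$ and $M=K_{\mathcal R}^{-1}(c)$ for an admissible
$\mathcal R$ and some $c\in(-1,1)$. Conversely, every such level set is
isoparametric.}

\hd{Corollary D.}{\sl Let $k$ and $n$ be as in Theorem C.

{\rm(i)} The space $\widetilde G_k(\R^n)$ contains an inhomogeneous
isoparametric hypersurface if and only if $k=2$ and $n$ is divisible by $4$.

{\rm(ii)} If $n\ne16$, every inhomogeneous one is a level set of
$$x\wedge y\longmapsto\sum_{i=1}^r\la J_ix,y\ra^2,\leqno(1.3)$$
where $J_1,\dots,J_r$ are anticommuting orthogonal complex structures on
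$\R^n$.}

\hd{Remark 1.2.} (i) Up to affine changes, the functions (1.3) are
restrictions of the polynomials of [FKM] to the Stiefel manifold. Closely
related constructions appear in [QT] and [R]. Our contribution is the proof
that there are no other examples.

(ii) For $n=16$ the curvature tensor of the Cayley plane gives a further
admissible tensor. Theorem C holds in this dimension, but we do not list the
admissible tensors on $\R^{16}$.

(iii) We do not classify isoparametric hypersurfaces in the remaining
irreducible spaces, such as Lie groups or complex Grassmannians.

\medskip
Section 2 fixes notation and states the results that we quote. Theorem A is
proved in Section 3 and Theorem B in Section 4. Section 5 treats hypersurfaces
in Grassmannians whose normal vectors have a kernel. Section 6 completes the
proofs of Theorem C and Corollary D.

\section{Basic notions}
Let $G$ be compact and connected, let $o=eK$, and let
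$\mathfrak g=\mathfrak k+\p$ be the Cartan decomposition. We extend the metric
to an invariant inner product on $\mathfrak g$, and then complex bilinearly.

Fix $0\ne\lambda\in\p$. Let $\z$ and $\mathfrak k_\lambda$ be its centralizers
in $\p$ and $\mathfrak k$, and let $\p_+$ and $\mathfrak k_+$ be their
orthogonal complements. Define $\Lambda_H$ and $\Lambda$ as above, with
$\lambda$ in place of $v$. Then $X^\sharp=[\lambda,\Lambda^{-1}X]$ defines an
isometry $\p_+\to\mathfrak k_+$, and
$$[H,X]=(\Lambda_HX)^\sharp,\qquad[H,X^\sharp]=-\Lambda_HX
\qquad(H\in\z,\ X\in\p_+).\leqno(2.1)$$
Thus $\Lambda_H$ does not depend on the chosen flat. It is symmetric, is linear
in $H$, and commutes with $\Lambda$.

\hd{Fact 1} ([HLO], [TT]). {\sl The normal geodesics of an isoparametric
hypersurface $M\subset N$ are closed and have the same length. The parallel
hypersurfaces and two focal submanifolds $F_\pm$, of codimensions
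$m_\pm+1\ge2$, partition $N$, and each parallel hypersurface is a tube over
$F_+$ and over $F_-$. A normal geodesic meets $F_+$ and $F_-$ alternately at
equal distances. These are its focal points, and their multiplicities are $m_+$
and $m_-$.}

\medskip
In particular $f=\cos s$ is a smooth function on $N$. The next fact is purely
topological.

\hd{Fact 2} ([M\"u, II], [GH]). {\sl Suppose that $S^{d+1}$ is the union of two
disc bundles with fibres of dimensions $m_\pm+1\ge2$, glued along their common
boundary. Then $\nu=2d/(m_++m_-)$ is $1,2,3,4$ or $6$. If $\nu=3$ or $6$, then
$m_+=m_-$. If $\nu=3$, then $m_\pm\in\{1,2,4,8\}$.}

\medskip
Let $V$ be a real or complex vector space with a non-degenerate symmetric
bilinear form, and let $\phi$ be an alternating $r$-form on $V$. We write
$\mathcal Q_\phi(v_1,\dots,v_{r-1})$ for the scalar square of the $1$-form
$\phi(v_1,\dots,v_{r-1},\cdot)$.

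\hd{Fact 3} ([BG]). {\sl If $r\ge3$ and $\mathcal Q_\phi$ is a non-zero
multiple of the Gram determinant of $v_1,\dots,v_{r-1}$, then $\dim V=r$, or
$(r,\dim V)$ is $(3,7)$ or $(4,8)$.}

\hd{Fact 4} ([N1], [N2]). {\sl Let $n\ne16$, and let $\mathcal R$ be an
algebraic curvature tensor on $\R^n$ whose Jacobi operators have the same
spectrum at all unit vectors. Then
$K_{\mathcal R}(x\wedge y)=c_0+\sum_ic_i\la J_ix,y\ra^2$ for some constants
$c_i$ and anticommuting orthogonal complex structures $J_i$.}

\section{Proof of Theorem A}
By Fact 1, a fixed multiple of $v$ is everywhere conjugate to a point of the
unit lattice of a maximal flat. The lattice is discrete, so all values of $v$
are conjugate to one vector $\lambda\in\p$. Put
$$P=\{g\in G\mid go\in M,\ g_*\lambda=v_{go}\}.$$
This is a compact manifold fibred over $M$. For $g\in P$ we use $g_*$ to regard
$A$, $B$ and $S$ as operators at $o$, and we identify $T_gP$ with a subspace of
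$\mathfrak g$ by left translation.

If $X+Y\in T_gP$ with $X\in\p$ and $Y\in\mathfrak k$, then $-AX=[Y,\lambda]$.
So the image of $A$ lies in $\p_+$, and $A\z=0$ by symmetry. With
$\psi=-\Lambda^{-1}A$ we obtain
$$T_gP=\mathcal L_g\oplus\mathfrak k_\lambda\oplus(\z\cap\lambda^\perp),\qquad
\mathcal L_g=\{X+(\psi X)^\sharp\mid X\in\p_+\}.\leqno(3.1)$$
Let $H_0\in\z\cap\lambda^\perp$. By (3.1), right multiplication by $\exp H_0$
preserves $P$. Hence, for $g'=g\exp H_0$, we have
$\mathcal L_{g'}={\rm Ad}(\exp(-H_0))\mathcal L_g$. Following the normal
geodesic from $g'o$, we also get
$$f(g\exp(H)o)=\cos(s_0+\la\lambda,H\ra)\qquad(g\in P,\ H\in\z).\leqno(3.2)$$

By (2.1), the $\p$-component of ${\rm Ad}(\exp(-H))(X+(\psi X)^\sharp)$ is
$$\big(\cos\Lambda_H-\sin(\Lambda_H)\Lambda^{-1}A\big)X.$$
Let $D_g(H)$ be the determinant of this operator on $\p_+$. The relation
between $\mathcal L_g$ and $\mathcal L_{g'}$ gives
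$D_g(H_0+t\lambda)=D_{g'}(t\lambda)D_g(H_0)$. For $H=t\lambda$ the operator
describes the $M$-Jacobi fields, so $D_g(t\lambda)$ is the volume density of
the parallel hypersurfaces. As $M$ is isoparametric, it is independent of $g$
for small $t$, and hence for all $t\in\C$. Therefore
$$D_g(H_0+t\lambda)=D_g(H_0)D_g(t\lambda).\leqno(3.3)$$
On the other hand, conjugating by $\Lambda^{1/2}$ gives
$$D_g(H)=\det\Big(\frac{I-iB}2\Big)\,e^{-i\tr\Lambda_H}
\det\big(I-e^{2i\Lambda_H}S\big).$$
Let $t\to+i\infty$ in (3.3). We find $D_g(H_0)=e^{-i\tr\Lambda_{H_0}}$. The
left side is real and $\tr\Lambda_{H_0}$ is linear in $H_0$. So
$\tr\Lambda_{H_0}=0$ and $D_g(H_0)=1$. It remains to prove (1.1) for
$H=t\lambda$.

Put $E(t)=\det(I-e^{2it\Lambda}S)$. Since $S$ is unitary and $\Lambda>0$, all
zeros of $E$ are real. They are the focal parameters, and their orders are the
multiplicities. By Fact 1, $E$ has the same zeros as the right side of (1.1).
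The quotient of the two is an entire function of order at most one without
zeros, so it has the form $e^{c_1t+c_2}$. It tends to $1$ as $t\to+i\infty$,
and so it equals $1$. Comparing the growth as $t\to-i\infty$ gives (1.2) for
$H=\lambda$, and hence for all $H$. \qed

The formula for the density gives
$\Delta s=\frac12|\lambda|^2(m_+\cot\frac s2-m_-\tan\frac s2)$, where
$\Delta={\rm div\,grad}$. Choose $\lambda$ dominant, and let $2\rho$ be the sum
of the positive restricted roots, counted with multiplicities. Then (1.2)
yields
$$\Delta f=-\la\lambda,\lambda+2\rho\ra f+{\rm const}.\leqno(3.4)$$

\section{A criterion for homogeneity and the proof of Theorem B}
Call a complex symmetric operator $T$ on $\p_+^\C$ {\it null} if
$\det(I-e^{2i\Lambda_H}T)=1$ for all $H\in\z$.

\hd{Lemma 4.1.}{\sl If $0$ is the only null operator, then $M$ is homogeneous.}

\pf{Proof.} The symmetric operators that satisfy (1.1) for all $H$ form an
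affine algebraic set. Suppose that it contains an unbounded sequence $T_r$.
After passing to a subsequence, choose $\tau_r\to\infty$ such that
$e^{-\tau_r\Lambda}T_re^{-\tau_r\Lambda}$ has norm one and converges. Replacing
$H$ by $H+i\tau_r\lambda$ in (1.1) shows that the limit is null, a
contradiction. So the algebraic set is bounded, and hence finite.

Consequently $S$, and with it $A$, is constant on a component $P_0$ of $P$. By
(3.1), $T_gP_0$ is a fixed subspace $\mathfrak h\subset\mathfrak g$. Thus $P_0$
is a compact integral manifold of the left invariant distribution
$\mathfrak h$. So $\mathfrak h$ is a subalgebra and $P_0$ is a coset of the
corresponding subgroup. Hence $M=P_0o$ is an orbit. \qed

Let $\mathfrak t\subset\z$ be an abelian subspace containing $\lambda$. Let
$\p_+=\bigoplus\p_\beta$ be the decomposition into weight spaces of the
$\Lambda_H$, $H\in\mathfrak t$. Write $z=e^{2i\Lambda_H}$ and
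$z^\beta=e^{2i\beta(H)}$. For a symmetric $T$ with blocks $T_{\beta\beta'}$,
let $\mathcal C(T)$ be the convex cone generated by the sums $\beta+\beta'$
with $T_{\beta\beta'}\ne0$. These sums are positive on $\lambda$, so the cone
is generated by its extreme rays.

For an extreme ray $\gamma$, let $T^\gamma$ be obtained from $T$ by keeping
only the blocks with $\beta+\beta'\in\gamma$. For a line $\ell$ parallel to
$\gamma$, let $T_\ell$ be the restriction of $T^\gamma$ to the sum of the
$\p_\beta^\C$ with $\beta\in\ell\cup(-\ell)$. Then $T^\gamma$ is the direct sum
of the $T_\ell$, one for each pair $\pm\ell$.

\hd{Lemma 4.2.}{\sl Let $\theta$ be an operator preserving every
$\p_\beta^\C$. Suppose that $\det(I-z\theta T)$ has no non-constant term whose
exponent lies on $\gamma$. Then $\det(I-z\theta T_\ell)=1$ for every $\ell$.}

\pf{Proof.} Expand the determinant in a basis of weight vectors. A term is
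given by a permutation $\pi$ of a set of basis vectors, with weights $\beta_r$,
and its exponent is
$$\sum_r\beta_r=\frac12\sum_r(\beta_r+\beta_{\pi(r)}).$$
As $\gamma$ is extreme, this lies on $\gamma$ only if every summand on the
right does. Hence $\det(I-z\theta T^\gamma)=1$. This is a product of
exponential polynomials with exponents on $\gamma$ and constant term $1$. Their
highest exponents add, so each factor is $1$. \qed

If $0\notin\ell$, then $T_\ell$ consists of a block $C$ joining $\ell$ with
$-\ell$, and of its transpose. The conclusion of Lemma 4.2 then reads
$$\det(I-z\theta C\,z\theta C^t)=1.\leqno(4.1)$$

\pf{Proof of Theorem B.} Take $\mathfrak t$ maximal abelian and $\theta=I$. The
root system is reduced and all $\p_\beta$ are one-dimensional. Suppose that
$T\ne0$ is null, and let $\gamma$ be an extreme ray of $\mathcal C(T)$. We show
that every $T_\ell$ vanishes, which is absurd.

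If $0\in\ell$, then $T_\ell$ is a single number and the claim is clear. Let
$0\notin\ell$. There are at most two root lengths, so $\ell$ contains at most
four roots. Only one of $\pm\alpha$ can be positive on $\lambda$. Hence the
numbers of rows and columns of $C$ add up to at most four.

If $C$ has one row or one column, (4.1) says that
$\sum_rc_r^2z^{\beta+\beta_r}=0$ with distinct exponents, and so $C=0$.
Otherwise $C=(c_{rr'})$ is a $2\times2$ matrix. Order its rows and columns
along $\gamma$. Then (4.1) becomes
$$\sum c_{rr'}^2z^{w_{rr'}}=(\det C)^2z^{w_{11}+w_{22}},\qquad
0<w_{11}<w_{12},w_{21}<w_{22}.$$
So $c_{11}=c_{22}=0$ and $c_{12}c_{21}=0$, and then $C=0$. Now apply
Lemma 4.1. \qed

\section{Normal vectors with a kernel}
In this section and the next, $N=\widetilde G_k(\R^n)$ and $G=SO(n)$, with
$k\ge2$ and $n\ge2k+2$. The tangent space at $x$ is ${\rm Hom}(x,x^\perp)$,
with the Hilbert--Schmidt norm. Let $o=e_1\wedge\dots\wedge e_k$, and let
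$u_1,\dots,u_k\in o^\perp$ be orthonormal. Let $H_b\in\p$ send $e_b$ to $u_b$
and the other $e_{b'}$ to $0$. The $H_b$ span a maximal abelian subspace
$\mathfrak a$, with dual basis $\ve_b$. The roots are $\pm\ve_b\pm\ve_{b'}$, of
multiplicity $1$, and $\pm\ve_b$, of multiplicity $n-2k$. We may take
$$\lambda=\sum\lambda_bH_b,\qquad\lambda_1\ge\dots\ge\lambda_k\ge0.$$
By (3.2) the $\lambda_b$ are integers. Let $j$ be the number of non-zero
$\lambda_b$.

\hd{Proposition 5.1.}{\sl If $j<k$, then $M$ is homogeneous.}

\medskip
Assume $j<k$, and let $\mathfrak t$ be the span of $H_1,\dots,H_j$. Let $W$ be
the orthogonal complement of $e_1,u_1,\dots,e_j,u_j$ in $\R^n$. Put
$W_0=W\cap o$, $W_1=W\cap o^\perp$ and $p=\dim W=n-2j$. The weights of
$\mathfrak t$ on $\p_+$ are of two kinds, with $b,b'\le j$.

The {\it long} weights are $\ve_b+\ve_{b'}$ for $b\ne b'$, and
$\ve_b-\ve_{b'}$ for $\lambda_b>\lambda_{b'}$. Their weight spaces are
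one-dimensional. The {\it short} weights are the $\ve_b$, with weight spaces
$${\rm Hom}(\R e_b,W_1)\oplus{\rm Hom}(W_0,\R u_b)\cong W.$$

An element $H'\in{\rm Hom}(W_0,W_1)$ lies in $\z\cap\lambda^\perp$ and commutes
with $\mathfrak t$. The operator $\Lambda_{H'}$ is zero on the long weight
spaces, and it is $\pm(H'+H'^t)$ on each short one. Let $\epsilon$ be
multiplication by $i$ on every copy of $W_0$, and the identity elsewhere. A
computation with $2\times2$ matrices gives
$e^{2i\Lambda_{H'}}=\epsilon\theta\epsilon$. Here $\theta$ is the identity on
the long weight spaces, and it acts on each short one as the same orthogonal
involution of $W$. As $H'$ varies, we obtain all orthogonal involutions of $W$
whose $(-1)$-eigenspace has dimension $k-j$. From now on $\theta$ runs over
these.

Put $S'=\epsilon S\epsilon$. It is symmetric and unitary. By Theorem A, all
exponents of $\det(I-z\theta S')$ lie on the ray of $\lambda$. Likewise, if $T$
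is null, then $\det(I-z\theta\,\epsilon T\epsilon)=1$. We abbreviate
$T_{\ve_b\ve_{b'}}$ to $T_{bb'}$.

\hd{Lemma 5.2.}{\sl Suppose that a symmetric $T$ and an extreme ray $\gamma$ of
$\mathcal C(T)$ satisfy the hypothesis of Lemma 4.2 for every $\theta$. Then
$j=k-1$, and $\gamma$ is spanned by some $\ve_b+\ve_{b'}$ with $b\ne b'$. The
only non-zero blocks of $T^\gamma$ are $T_{bb'}$ and its transpose. Moreover
$T_{bb'}$ is skew-symmetric and has square zero.}

\pf{Proof.} On $W$, the involutions $\theta$ are not scalar and have trace
$n-2k\ne0$. So they span all symmetric matrices.

If $0\in\ell$, then $\ell$ contains at most one weight, and Lemma 4.2 gives
$\tr(\theta T_\ell)=0$ for all $\theta$. Hence $T_\ell=0$.

Let $0\notin\ell$. The weights and their negatives have coordinates in
$\{0,\pm1\}$. So $\ell$ contains at most three of them, and if it contains
three, then the two outer ones are long. Linear functions are monotone on
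$\ell$. Hence either $C$ joins two short weights, or one of $\pm\ell$ carries
at most one weight $\beta$, and this weight is long. In the second case (4.1)
gives $\sum_rz^{\beta+\beta_r}c_r^t\theta c_r=0$, where each $c_r$ is a number
or a vector in $W^\C$. The exponents are distinct, so all $c_r$ vanish.

There remains the case $C=T_{bb'}\ne0$ with $b\ne b'$. Then $C\theta C^t\theta$
is nilpotent for all $\theta$. Let $y,y'\in W$ be orthonormal and put
$w=y+iy'$. Let the $(-1)$-eigenspace of $\theta$ be spanned by
$\cos t\,y+\sin t\,y'$ and a fixed subspace orthogonal to $y,y'$. The part of
$\theta$ depending on $t$ is
$$-\tfrac12\big(e^{-2it}ww^t+e^{2it}\bar w\bar w^t\big).$$
The coefficient of $e^{-4it}$ in $\tr(C\theta C^t\theta)=0$ gives $w^tCw=0$.
This holds for all isotropic $w$, so $C=cI+\Theta$ with $\Theta$ skew.

Suppose $k-j\ge2$, so that $p\ge6$. We can rotate two vectors independently,
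through angles $t_1$ and $t_2$. The coefficient of $e^{-2i(t_1+t_2)}$ gives
$w_1^t\Theta w_2=0$. Thus $\Theta$ vanishes on all isotropic $2$-planes, and so
$\Theta=0$. Then $pc^2=0$, which contradicts $C\ne0$.

So $k-j=1$ and $\theta=I-2yy^t$. The trace condition reads
$pc^2-\tr\Theta^2+4y^t\Theta^2y=0$ for all unit vectors $y$. Hence
$\Theta^2=\kappa I$ with $pc^2=(p-4)\kappa$. Since $\det C=0$, we also have
$c^2=\kappa$. Therefore $c=\kappa=0$. \qed

If $j\le k-2$ or $j=1$, Lemma 5.2 shows that $0$ is the only null operator, and
Lemma 4.1 applies. For the rest of the section we assume $j=k-1\ge2$.

\hd{Lemma 5.3.}{\sl We have $\lambda_1=\dots=\lambda_j$ and $S'_{11}=0$. If
$j\ge3$, then $S'_{12}$ is skew-symmetric and has square zero.}

\pf{Proof.} By Lemma 5.2, each extreme ray of $\mathcal C(S')$ is spanned by
$\lambda$ or by some $\ve_b+\ve_{b'}$ with $b\ne b'$. In particular the
elements of $\mathcal C(S')$ have non-negative coordinates.

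Suppose $\lambda_1>\lambda_j$, so that $\beta=\ve_1-\ve_j$ is a weight. As $S'$
is invertible, $S'_{\beta\beta'}\ne0$ for some $\beta'$. The $j$-th coordinate
of $\beta+\beta'$ is non-negative, so $\beta'=\ve_j$ or $\beta'=\ve_j+\ve_b$
with $b<j$. Then $\beta+\beta'$ lies in the face of $\mathcal C(S')$ on which
the $j$-th coordinate vanishes. This face does not contain $\lambda$, so it is
generated by vectors $\ve_b+\ve_{b'}$. It contains no positive multiple of
$\ve_1$. Hence $\beta+\beta'=\ve_1+\ve_b$ with $1<b<j$, and this vector spans
an extreme ray. But on that ray Lemma 5.2 allows no block between long weights.
So $\lambda_1=\lambda_j$.

Now $\mathcal C(S')$ lies in the cone generated by all the $\ve_b+\ve_{b'}$
with $b\ne b'$. This cone does not contain $\ve_1$, so $S'_{11}=0$. If $j\ge3$,
then $\ve_1+\ve_2$ spans an extreme ray of it, different from the ray of
$\lambda$. If $S'_{12}\ne0$, Lemma 5.2 applies to this ray. \qed

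Write $a=\lambda_1$, $z_b=(e_b-iu_b)/\sqrt2$ and
$\zeta=z_1\wedge\dots\wedge z_j$. Let $\mathcal O$ be the complex manifold of
isotropic $j$-planes in $\C^n$, and let $Z_0\in\mathcal O$ be the span of the
$z_b$. Consider the Fourier coefficient
$$Q(g)=\int_{\exp\mathfrak a}f(g\exp(H)o)\,e^{-i\la\lambda,H\ra}\,dH
\qquad(g\in G),$$
taken with respect to the normalized Haar measure. By (3.2), $Q=e^{is_0}/2$ on
$P$.

By (3.4), $f$ is a constant plus finitely many matrix coefficients of spherical
representations. Their highest weights $\mu$ satisfy
$\la\mu,\mu+2\rho\ra=\la\lambda,\lambda+2\rho\ra$. The dominant vector
$\lambda$ can be a restricted weight of such a representation only if
$\mu=\lambda$, and then its weight space is the highest weight line
[He, Ch.~V]. This representation is the $a$-th Cartan power of
$\bigwedge^j\C^n$. Hence
$$Q(g)=q(g\zeta)$$
for a homogeneous polynomial $q$ of degree $a$ on $\bigwedge^j\C^n$. There is
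an element of $K$ which fixes the $e_b$ and changes the signs of the $u_b$.
Since $f$ is real, it follows that $q(g\bar\zeta)=\overline{q(g\zeta)}$.

Next we compute the derivatives of $Q$ along left invariant vector fields. For
$X\in\p_+^\C$ put $X^\pm=X\mp iX^\sharp$. The fields $X^+$ annihilate $Q$. An
element $Y$ of the centralizer of $\lambda$ multiplies $Q$ by
$i\la\lambda,Y\ra$. The vectors of $\mathcal L_g$ are
$$X+(\psi X)^\sharp=\tfrac12(X+i\psi X)^++\tfrac12(X-i\psi X)^-.\leqno(5.1)$$
The operator $I-i\psi$ is invertible and $Q$ is constant on $P$. So $Y^-Q=0$ on
$P$ for all $Y\in\p_+^\C$. Differentiate this once more along (5.1), and use
$\la\lambda,[X^+,Y^-]\ra=2i\la\Lambda X,Y\ra$ and
$I+i\psi=-\Lambda^{-1/2}\bar S\Lambda^{1/2}(I-i\psi)$. We obtain, on $P$,
$$Y^-Q=0,\qquad
X^-Y^-Q=-2\la\bar S\Lambda^{1/2}X,\Lambda^{1/2}Y\ra\,Q.\leqno(5.2)$$

For $w\in W^\C$ define $E_{b,w}\in\mathfrak{so}(n,\C)$ by
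$E_{b,w}u=\la u,\bar z_b\ra w-\la u,w\ra\bar z_b$. These are the vectors $X^-$
with $X$ of weight $\ve_b$. Up to a constant, $X$ corresponds to
$\epsilon^{\pm1}w$. By (5.2), the bilinear form
$(w,w')\mapsto E_{b,w}E_{b',w'}Q$ is therefore a multiple of the complex
conjugate of $S'_{bb'}$, possibly conjugated by the orthogonal map
$\epsilon^2$. So Lemma 5.3 gives the following on $P$.

\medskip
(a) $E_{b,w}Q=0$ and $E_{1,w}E_{1,w}Q=0$.

(b) If $j\ge3$, the form $E_{1,w}E_{2,w'}Q$ is skew and has square zero.

\medskip
By (5.1), the set $PZ_0$ contains a totally real submanifold of $\mathcal O$ of
maximal dimension. (For spheres, $PZ_0$ is the Lagrangian Gauss image of $M$;
see [MO].) This gives the following principle.

\medskip
(c) Let a connected complex manifold be fibred holomorphically over
$\mathcal O$. A holomorphic function on it which vanishes over $PZ_0$ vanishes
identically.

\medskip
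The group $SO(j)$, rotating the $e_b$ and the $u_b$ simultaneously, preserves
$P$. Its orbits in the Grassmannians of subspaces of $Z_0$ are Zariski dense.
So, when we check an algebraic condition on subspaces of $gZ_0$ for all
$g\in P$, it is enough to consider subspaces spanned by some of the $gz_b$.

\hd{Lemma 5.4.}{\sl On decomposable isotropic $j$-vectors, $q$ is a multiple of
$\phi^a$ for a non-zero real $j$-form $\phi$ on $\R^n$.}

\pf{Proof.} For a basis $(y_1,\dots,y_j,w)$ of an isotropic $(j+1)$-plane, put
$$h(t)=q((y_1+tw)\wedge y_2\wedge\dots\wedge y_j).$$
The quantity $ah(0)h''(0)-(a-1)h'(0)^2$ is a holomorphic function of the basis.
It is the Hessian of a binary form of degree $a$, so it is unchanged if a
combination of the $y_b$ is added to $w$. By (a) it vanishes whenever the $y_b$
span a point of $PZ_0$. By (c) it vanishes identically. Thus every $h$ is a
constant times the $a$-th power of a polynomial of degree at most one.

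So the divisor $\{q=0\}\subset\mathcal O$ meets a general line of $\mathcal O$
in a single point. Since $\mathcal O$ is homogeneous, a general line meets the
reduced divisor transversally. Hence the reduced divisor has degree one. As
$n\ge2j+4$, the Picard group of $\mathcal O$ is generated by the Pl\"ucker
bundle, whose sections are the $j$-forms. So $q$ is a multiple of $\phi^a$ for
a $j$-form $\phi$. The divisor is invariant under complex conjugation, and
hence $\phi$ can be taken real. \qed

\pf{Proof of Proposition 5.1.} For an isotropic $r$-plane $Z\subset\C^n$,
inserting a basis of $Z$ into $\phi$ gives a $(j-r)$-form $\phi_Z$ on
$Z^\perp/Z$. Let $(\mathrm T_r)$ be the statement that $\mathcal Q_{\phi_Z}=0$
for all such $Z$.

{\it Step 1. If $r\le j-2$ and $(\mathrm T_{r+1})$ holds, then each
$\mathcal Q_{\phi_Z}$ with $\dim Z=r$ is a multiple of the Gram determinant.}
Suppose that $v_1$ is isotropic and orthogonal to the other arguments. Then
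$\mathcal Q_{\phi_Z}(v_1,\dots)$ is a value of $\mathcal Q_{\phi_{Z+\C v_1}}$,
and so it is zero. Now fix general $v_2,\dots,v_{j-r-1}$. On their orthogonal
complement, $\mathcal Q_{\phi_Z}$ is a quadratic form in $v_1$ that vanishes on
the isotropic cone. So it is a multiple of $\la v_1,v_1\ra$. Hence the ratio of
$\mathcal Q_{\phi_Z}$ to the Gram determinant does not depend on $v_1$. By
symmetry it is constant.

{\it Step 2. $(\mathrm T_{j-1})$ holds.} Let $g\in P$, and write $\phi$ for
$g^*\phi$. By (a),
$$\phi(w,z_2,\dots,z_j)=0\quad(w\in W^\C),\qquad
\phi(\bar z_1,z_2,\dots,z_j)=0.$$
The second equation holds because
$E_{1,w}^2\zeta=-\la w,w\ra\bar z_1\wedge z_2\wedge\dots\wedge z_j$. So, for
$Z$ spanned by $z_2,\dots,z_j$, the $1$-form $\phi_Z$ is a multiple of
$\la\bar z_1,\cdot\ra$ and has square zero. Now apply (c).

{\it Step 3. If $j\ge3$, then $(\mathrm T_{j-2})$ holds.} With $g$ as before,
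let $Z$ be spanned by $z_3,\dots,z_j$, and put $\Omega=\phi_Z$. We have
$$E_{1,w}E_{2,w'}\zeta=(w\wedge w'-\la w,w'\ra z_1\wedge\bar z_1)
\wedge z_3\wedge\dots\wedge z_j.$$
So (a) and (b) show that the restriction of $\Omega$ to $W^\C$ has square zero.
By (a), $\Omega(w,z_1)=\Omega(w,z_2)=0$. Hence $\mathcal Q_\Omega(w)=0$ for all
$w\in W^\C$, and $\mathcal Q_\Omega=0$ by Steps 1 and 2. Apply (c) again.

{\it Step 4.} Let $j\ge3$. For $r\le j-3$, the form $\phi_Z$ has degree
$j-r\ge3$, on a space of dimension $n-2r\ge2(j-r)+4$. By Step 1 and Fact 3,
$(\mathrm T_{r+1})$ implies $(\mathrm T_r)$. Starting from Step 3 we reach
$(\mathrm T_0)$. This is impossible for a non-zero real form.

Therefore $j=2$ and $k=3$. By Steps 1 and 2, $\phi$ is a multiple of the
K\"ahler form of an orthogonal complex structure on $\R^n$. So $Q$ is invariant
under left multiplication by the corresponding group $U(n/2)$. For
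$Y\in\mathfrak u(n/2)$ and $g\in P$, (5.2) gives
$$0=\frac d{dt}\Big|_{t=0}Q(\exp(tY)g)
=i\la\lambda,{\rm Ad}(g^{-1})Y\ra\,Q(g).$$
Thus the Killing field $Y$ is tangent to $M$. The group $U(n/2)$ acts on
$\widetilde G_3(\R^n)$ with cohomogeneity one, the invariant being the K\"ahler
angle. Hence $M$ is one of its orbits. \qed

\section{Proofs of Theorem C and Corollary D}
We keep the notation of Section 5 and now assume $\lambda_k>0$. Put $d=n-k-1$.
For an oriented $(k-1)$-plane $U$, the planes $U\wedge y$ with $y\in U^\perp$
and $|y|=1$ form a totally geodesic unit sphere $Y_U=S^{d+1}$. Let $f_U$ be the
restriction of $f$ to $Y_U$. Its gradient at $y$ is the value on $y$ of the
homomorphism ${\rm grad}f$.

All non-zero normal vectors of the parallel hypersurfaces and of $F_\pm$ are
injective homomorphisms. Hence $f_U$ has no critical values other than $\pm1$,
and $Y_U$ is transversal to $F_\pm$. In particular $f_U$ is not constant, so it
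takes both values $\pm1$. Thus $Y_U$ is the union of two disc bundles over
$F_\pm\cap Y_U$, with fibres of dimensions $m_\pm+1$. Their common boundary
$\Sigma=f_U^{-1}(0)$ is connected, because $m_\pm\ge1$. Let $\nu$ be as in
Fact 2.

\hd{Lemma 6.1.}{\sl We have $\nu\le2$ and $\lambda_1=\dots=\lambda_k=\nu$.
Moreover $d$ is odd.}

\pf{Proof.} Fix an oriented $(k-2)$-plane $U_0$. Then $U_0^\perp=\R^l$ with
$l=d+3$. The orthonormal pairs $(x,y)$ in $\R^l$ with
$f(U_0\wedge x\wedge y)=0$ form a subbundle, with fibre $\Sigma$, of the
Stiefel fibration $V_2(\R^l)\to S^{l-1}$. So the boundary map
$\pi_{l-1}(S^{l-1})\to\pi_{l-2}(S^{l-2})$ factors through $\pi_{l-2}(\Sigma)$.
As $\Sigma$ is a proper subset of $S^{l-2}$, this map is zero. It is also
multiplication by the Euler characteristic of $S^{l-1}$. Hence $l$ is even and
$d$ is odd. By Fact 2, either $\nu\le2$, or $\nu=3$, $m_\pm=1$ and $l=6$.

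Suppose that the latter holds. Adding the unit gradient of $f_U$ as a third
vector maps our subbundle fibrewise into $V_3(\R^6)\to S^5$. So the boundary
map $\pi_5(S^5)\to\pi_4(V_2(\R^5))$ factors through $\pi_4(\Sigma)$. Since
$F_+\cap Y_U$ has codimension two, Alexander duality gives a class in
$H^1(\Sigma;\Z_2)$ that is non-zero on the normal circles. Let $\Sigma'$ be the
corresponding connected double cover.

The space $V_2(\R^5)$ is $2$-connected and has $\pi_3=\Z_2$. So maps from the
$3$-manifold $\Sigma'$ to it are classified by $H^3(\Sigma';\Z_2)$. The
covering induces zero on $H^3(\,\cdot\,;\Z_2)$, and hence the composite
$\Sigma'\to\Sigma\to V_2(\R^5)$ is null-homotopic. As
$\pi_4(\Sigma')=\pi_4(\Sigma)$, the boundary map vanishes. Then $S^5$ has two
independent vector fields, which is false. So $\nu\le2$.

Let $j'$ be the number of indices $b$ with $\lambda_b>\lambda_k$. We have
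$\tr\Lambda_{H_k}=(k-1)+(n-2k)-j'=d-j'$. So (1.2) gives
$$\lambda_k=\nu\,(1-j'/d).$$
The left side is a positive integer, $\nu\le2$, and $d$ is odd. Hence $j'=0$.
\qed

By Lemma 6.1, $|{\rm grad}f_U|^2=\nu^2(1-f_U^2)$. So $\nu^{-1}\arccos f_U$ is
the distance from $F_+\cap Y_U$ in $Y_U$. Geodesics normal to $F_+\cap Y_U$
minimize this distance up to length $\pi/\nu$.

If $\nu=1$, it follows that $F_+\cap Y_U$ is a point and that $f_U$ is linear,
of norm one. If $\nu=2$, then $F_+\cap Y_U$ has no focal point at distance less
than $\pi/2$, so it is totally geodesic. It is connected and has dimension
$d-m_+=m_-$. Hence $f_U$ is a quadratic form with eigenvalues $\pm1$, of
multiplicities $m_\mp+1\ge2$.

We shall use the following device of Steenrod [St, \S27]. Suppose that a vector
bundle over a simply connected suspension splits into summands of ranks
$r\le r'$. Then it has $r$ independent sections. Indeed, its clutching function
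is ${\rm diag}(A_1,I)\,{\rm diag}(I,A_2)$. Conjugation along a path in
$SO(r+r')$ moves the first factor into the block $SO(r')$.

\hd{Lemma 6.2.}{\sl If $\nu=2$, then $k=2$.}

\pf{Proof.} Suppose $k\ge3$, and fix a $(k-3)$-plane. Its orthogonal complement
is $\R^{l+1}$, where $l=d+3$ is even and $l\ge8$. Over $V_2(\R^{l+1})$, the
bundle with fibre $\{u,x\}^\perp$ at $(u,x)$ splits into the two eigenbundles
of the forms $f_U$. Both have rank at least two. The $l$-skeleton
$X=S^{l-1}\cup_2e^l$ of $V_2(\R^{l+1})$ is a simply connected suspension. So
its inclusion lifts to a map $X\to V_4(\R^{l+1})$.

By [Bo], $H^*(V_4(\R^{l+1});\Z_2)$ has generators $h_r$ of degree $r$, for
$l-3\le r\le l$, with $Sq^2h_r=\binom r2h_{r+2}$. The classes $h_{l-1}$ and
$h_l$ come from $V_2(\R^{l+1})$, and they are non-zero on $X$. The classes
$h_{l-3}$ and $h_{l-2}$ vanish on $X$ for reasons of degree. Since $l$ is even,
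one of $\binom{l-3}2$ and $\binom{l-2}2$ is odd. This is a contradiction. \qed

\pf{Proof of Theorem C.} If $n\le2k+1$, apply Theorem B. Let $n\ge2k+2$. By
Proposition 5.1 we may assume $\lambda_k>0$. Define
$$\Phi(v_1,\dots,v_k)=|v_1\wedge\dots\wedge v_k|^\nu\,
f\Big(\frac{v_1\wedge\dots\wedge v_k}{|v_1\wedge\dots\wedge v_k|}\Big),$$
with $\Phi=0$ on dependent vectors. We have shown that $\Phi$ is a homogeneous
polynomial of degree $\nu$ in each variable.

If $\nu=1$, then $\Phi$ is an alternating $k$-form and $\mathcal Q_\Phi$ is the
Gram determinant. By Fact 3, $k=2$. So $\Phi(x,y)=\la Jx,y\ra$ for an
orthogonal complex structure $J$, and $M$ is an orbit of $U(n/2)$.

If $\nu=2$, then $k=2$ by Lemma 6.2. Now $\Phi$ is a symmetric biquadratic form
with $\Phi(x,y+tx)=\Phi(x,y)$. So $\Phi(x,y)=\la\mathcal R(y,x)x,y\ra$ for an
algebraic curvature tensor $\mathcal R$. Its Jacobi operators are the forms
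$f_U$. Hence $\mathcal R$ is admissible and $f=K_{\mathcal R}$.

Conversely, let $\mathcal R$ be admissible and put $f=K_{\mathcal R}$. The
trace $\tau$ of the Jacobi operator is constant on unit vectors, by continuity.
The tangent space at $x\wedge y$ is the orthogonal sum of the tangent spaces of
the totally geodesic spheres $Y_x$ and $Y_y$. On each of them $f$ is a
quadratic form with eigenvalues $\pm1$. Hence
$$|{\rm grad}f|^2=8(1-f^2),\qquad\Delta f=4\big(\tau-(n-1)f\big).$$
So the regular level sets are parallel and have constant mean curvature. They
are connected, because $f^{-1}(\pm1)$ have codimension at least two. \qed

\pf{Proof of Corollary D.} An admissible tensor splits $TS^{n-1}$ into two
subbundles of rank at least two. By Steenrod's device, $S^{n-1}$ then has two
independent vector fields, and so $4$ divides $n$. With Theorem C this proves
the ``only if'' part of (i).

For (ii), apply Fact 4. The Jacobi operator at $x$ has eigenvalue $c_0+c_i$ on
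$J_ix$, and eigenvalue $c_0$ on the orthogonal complement of these vectors in
$x^\perp$. If this complement is zero, then $\sum_i\la J_ix,y\ra^2=1$, and we
can eliminate one $J_i$. As there are only two eigenvalues, the non-zero $c_i$
with $i\ge1$ are equal. So $K_{\mathcal R}$ is an affine function of (1.3).

Finally, let $4$ divide $n$, so that $n\ge8$. Take $r=2$ in (1.3), and call
this function $h$. Then $2h-1$ is the sectional curvature of an admissible
tensor. We claim that the isoparametric hypersurface $M=h^{-1}(c)$, $0<c<1$, is
not homogeneous.

A connected subgroup of $SO(n)$ that preserves $M$ preserves the parallel
hypersurfaces, and hence $h$. So it preserves the field of planes
$\Pi_x={\rm span}(J_1x,J_2x)$. For any unit vector $y\in\Pi_x$ we have
$\Pi_y\cap x^\perp=\R J_1J_2x$. Therefore the subgroup also preserves the
function $\la J_1J_2x,y\ra^2$. Since $n\ge8$, this function takes every value
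in $[0,1-c]$ on $M$. So the subgroup is not transitive on $M$. \qed

\section*{References}
{\small\parindent0pt\parskip2pt

[Bo] A. Borel, La cohomologie mod 2 de certains espaces homog\`enes, Comment.
Math. Helv. {\bf27} (1953) 165--197.

[BG] R. B. Brown and A. Gray, Vector cross products, Comment. Math. Helv.
{\bf42} (1967) 222--236.

[Chi] Q.-S. Chi, Isoparametric hypersurfaces with four principal curvatures,
IV, J. Differential Geom. {\bf115} (2020) 225--301.

[Chr] U. Christ, Homogeneity of equifocal submanifolds, J. Differential Geom.
{\bf62} (2002) 1--15.

[D] M. Dom\'\i nguez-V\'azquez, Isoparametric foliations on complex projective
spaces, Trans. Amer. Math. Soc. {\bf368} (2016) 1211--1249.

[DG] M. Dom\'\i nguez-V\'azquez and C. Gorodski, Polar foliations on
quaternionic projective spaces, Tohoku Math. J. {\bf70} (2018) 353--375.

[DMR] M. Dom\'\i nguez-V\'azquez, R. A. E. Mendes and M. Radeschi, Polar
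foliations on the Cayley plane, arXiv:2611.11638.

[FKM] D. Ferus, H. Karcher and H. F. M\"unzner, Cliffordalgebren und neue
isoparametrische Hyperfl\"achen, Math. Z. {\bf177} (1981) 479--502.

[GH] K. Grove and S. Halperin, Dupin hypersurfaces, group actions and the
double mapping cylinder, J. Differential Geom. {\bf26} (1987) 429--459.

[HLO] E. Heintze, X. Liu and C. Olmos, Isoparametric submanifolds and a
Chevalley-type restriction theorem, AMS/IP Stud. Adv. Math. {\bf36} (2006)
151--190.

[He] S. Helgason, Groups and geometric analysis, Academic Press, 1984.

[Koi] N. Koike, A Cartan type identity for isoparametric hypersurfaces in
symmetric spaces, Tohoku Math. J. {\bf66} (2014) 435--454.

[Kol] A. Kollross, A classification of hyperpolar and cohomogeneity one
actions, Trans. Amer. Math. Soc. {\bf354} (2002) 571--612.

[MO] H. Ma and Y. Ohnita, On Lagrangian submanifolds in complex hyperquadrics
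and isoparametric hypersurfaces in spheres, Math. Z. {\bf261} (2009) 749--785.

[M\"u] H. F. M\"unzner, Isoparametrische Hyperfl\"achen in Sph\"aren, I, Math.
Ann. {\bf251} (1980) 57--71; II, Math. Ann. {\bf256} (1981) 215--232.

[N1] Y. Nikolayevsky, Osserman manifolds of dimension 8, Manuscripta Math.
{\bf115} (2004) 31--53.

[N2] Y. Nikolayevsky, Osserman conjecture in dimension $n\ne8,16$, Math. Ann.
{\bf331} (2005) 505--522.

[QT] C. Qian and Z. Tang, Isoparametric foliations, a problem of Eells--Lemaire
and conjectures of Leung, Proc. London Math. Soc. {\bf112} (2016) 979--1001.

[R] M. Radeschi, Clifford algebras and new singular Riemannian foliations in
spheres, Geom. Funct. Anal. {\bf24} (2014) 1660--1682.

[St] N. Steenrod, The topology of fibre bundles, Princeton Univ. Press, 1951.

[TT] C. L. Terng and G. Thorbergsson, Submanifold geometry in symmetric spaces,
J. Differential Geom. {\bf42} (1995) 665--718.

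[U] F. Urbano, On hypersurfaces of $S^2\times S^2$, Comm. Anal. Geom. {\bf27}
(2019) 1381--1416.

[W] T. Wang, Isoparametric foliations of $S^n\times S^n$ of codimension 1,
arXiv:2607.21500.

}
\end{document}
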